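# Long Products of Torsion Elements in the Symplectic Cobordism Ring

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ideal of elements of finite order in the symplectic cobordism ring $MSp_*$ is not nilpotent. For every $p$ we construct $p$ such elements whose product has arbitrarily large order. The greatest length of a nonzero product in dimensions up to $n$ grows like $\log n$, and so does the greatest Adams–Novikov filtration.

*Key words and phrases.* Symplectic cobordism ring, Adams–Novikov spectral sequence, Ray's elements, nilpotence.

## Introduction

After Thom had reduced cobordism to homotopy theory, the cobordism rings of most classical groups were computed within about a dozen years. Milnor and Novikov showed that the complex cobordism ring has no torsion. Conner and Floyd [CF1] found the torsion of $MSU_*$, where any product of three elements of finite order is zero. The symplectic ring is still unknown. Novikov [N] proved that $MSp_*[\frac12]$ is a polynomial ring, so the difficulty lies in the 2-primary ideal $\operatorname{Tors}MSp_*$.

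The basic elements of this ideal are Ray's classes $\theta_1\in MSp_1$ and $\Phi_i\in MSp_{8i-3}$, which have order two [R]. Vershinin [V2] proved that cobordism with singularities of the types $\theta_1,\Phi_1,\Phi_2,\Phi_4,\dots$ has no torsion. Kochman [K] computed the first hundred stems.

Anisimov and Vershinin [AV] obtained elements of order four as Massey products $\langle\Phi_i,2,\Omega_1\rangle$. Their main step uses Landweber–Novikov operations to show that a product of three torsion classes is not a boundary in the Adams–Novikov spectral sequence. Botvinnik and Kochman [BK1], [BK2] constructed elements of every order $2^k$.

Less is known about multiplication. By the nilpotence theorem [DHS], $\operatorname{Tors}MSp_*$ is the nilradical of $MSp_*$; see [No]. Most triple products of Ray's elements are nonzero [V1]. Gorbunov and Ray [G], [GR] proved that $\theta_1\Phi_i\Phi_j=0$ and $\Phi_i^{2i+3}=0$. Bakuradze [B1], [B2] then showed that all fourfold products of Ray's elements vanish.

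So the ideal generated by Ray's elements is nilpotent. This leaves two questions. Is the whole torsion ideal nilpotent? Is there at least one exponent that works for all its elements? We know of no earlier answer to either question. We show that both answers are negative, and we find the rate of growth.

Let $\ell(n)$ be the greatest number of homogeneous torsion elements having a nonzero product of dimension at most $n$. Let $\varphi(n)$ be the greatest Adams–Novikov filtration of a nonzero element of dimension at most $n$.

**Main Theorem.** *(i) For all $p,N\ge1$ there are torsion elements $\Gamma_1,\dots,\Gamma_p\in MSp_*$, of dimensions congruent to $3$ modulo $4$ and less than $2^{25p+8N+3}$, whose product has order at least $2^N$ and Adams–Novikov filtration exactly $p$. In particular, the ideal $\operatorname{Tors}MSp_*$ is not nilpotent.*

*(ii) For all $n\ge2$,*
$$\tfrac1{26}\log_2n-2\;\le\;\ell(n)\;\le\;\varphi(n)\;\le\;3\log_2n .$$

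*(iii) For every $r$ there is a homogeneous torsion element $\gamma\in MSp_*$ with $\gamma^r\ne0$.*

As in [AV], elements of higher order are built from Ray's construction. They are multiplied in the Adams–Novikov spectral sequence. A Landweber–Novikov operation then shows that the product is not a boundary. However, we do not list the possible sources of a differential. We make the order of the product so large that the differentials cannot kill it.

Bounding differentials by an Adams operation is a standard device; see for example [So]. The series $Y(z)$ used below is essentially the exponential of Buchstaber's two-valued formal group [Bu].

In Chapter 1 we bound the orders of the differentials. In Chapter 2 we define the elements $\Gamma_s$ and evaluate their projections on an explicit family of formal groups. Chapter 3 estimates the order of their product in the initial term. In Chapter 4 we prove the Main Theorem. The theorems of Bakuradze and Vershinin quoted above are used only for the last inequality in (ii).

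## Chapter 1. Action of a Landweber–Novikov operation on the spectral sequence

### 1.1. Preliminary information

All spectra are localized at 2. Let $\sigma$, $L$, $\xi$ be the canonical line bundles over $\mathbb{RP}^\infty$, $\mathbb{CP}^\infty$, $\mathbb{HP}^\infty$. Let $\mathrm{pf}_1$ be the first Conner–Floyd symplectic Pontryagin class [CF2]. Put
$$y=\mathrm{pf}_1(\xi),\qquad Y=\mathrm{pf}_1(L\otimes_{\mathbb C}\mathbb H),\qquad z=c_1(L)\in H^2(\mathbb{CP}^\infty).$$
The sign is chosen so that $Y$ reduces to $z^2$. We use the following standard facts [A], [Ra1].

1\) Let $I$ be the fibre of $S^0\to MU$. An element of $MSp_*$ has filtration at least $s$ if it lifts to $I^{\wedge s}\wedge MSp$. The Adams–Novikov spectral sequence is multiplicative. Its term $E_2^{s,*}$ is the cohomology of the complex
$$C^s=\pi_*(MU^{\wedge(s+1)}\wedge MSp).$$
These rings are torsion-free and concentrated in even degrees. In particular, torsion elements have positive filtration.

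2\) The $s+1$ complex orientations and the class $Y$ have rational expansions
$$x_t(z)=z+\sum_{i\ge1}\nu_{t,i}z^{i+1}\quad(0\le t\le s),\qquad Y(z)=z^2+\sum_{i\ge1}\mu_iz^{2i+2},$$
where $\deg\nu_{t,i}=2i$ and $\deg\mu_i=4i$. The ring $C^s\otimes\mathbb Q$ is polynomial on these coefficients, and the $\mu_i$ generate $MSp_*\otimes\mathbb Q$.

So a cochain $\alpha$ can be evaluated on any tuple of series of this shape over a $\mathbb Q$-algebra. We write $\alpha(Y;x_0,\dots,x_s)$ for the value. The coboundary and the product are
$$(\delta\alpha)(Y;x_0,\dots,x_{s+1})=\sum_t(-1)^t\alpha(Y;x_0,\dots,\widehat{x_t},\dots,x_{s+1}),$$
$$(\alpha\beta)(Y;x_0,\dots,x_{s+s'})=\alpha(Y;x_0,\dots,x_s)\,\beta(Y;x_s,\dots,x_{s+s'}).$$

3\) Let $A$ be a torsion-free $\mathbb Z_{(2)}$-algebra. Call a tuple over $A\otimes\mathbb Q$ *integral* if the following conditions hold:

- $x_0$ is the exponential of a formal group law over $A$;
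- $x_t\in A[[x_0]]$ for all $t$;
- $Y\in A[[x_0\bar x_0]]$, where $\bar x_0(z)=x_0(-z)$.

Every element of $C^s$ takes a value in $A$ on an integral tuple. This follows from Quillen's theorem and the usual polynomial generators of $MU_*MU$ and $MU_*MSp$.

### 1.2. Orders of the differentials

The quaternionic bundle $\operatorname{Sym}^3\xi$ restricts over $\mathbb{CP}^\infty$ to $(L^3\oplus L)\otimes_{\mathbb C}\mathbb H$. Hence the class
$$\tfrac19\bigl(\mathrm{pf}_1(\operatorname{Sym}^3\xi)-\mathrm{pf}_1(\xi)\bigr)\in MSp^4(\mathbb{HP}^\infty)$$
restricts to $Y^\psi(z)=Y(3z)/9$, and it is a symplectic orientation. By the universal property of $MSp$ it defines a multiplicative operation $\psi\colon MSp\to MSp$. On cochains,
$$(\psi\alpha)(Y;x_0,\dots,x_s)=\alpha(Y^\psi;x_0,\dots,x_s).$$

**Lemma 1.1.** *The operation $\psi$ acts on $E_2^{s,2d}$ as multiplication by $3^d$.*

*Proof.* Put $x^\psi(z)=x(3z)/3$. For $\alpha$ of degree $2d$, homogeneity gives $\alpha(Y^\psi;x_0^\psi,\dots,x_s^\psi)=3^d\alpha$. Define
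$$(\mathcal P\alpha)(Y;x_0,\dots,x_{s-1})=\sum_t(-1)^t\alpha(Y^\psi;x_0,\dots,x_t,x_t^\psi,\dots,x_{s-1}^\psi).$$
Since $x_t^\psi=\frac13[3](x_t)$, the tuples on the right are integral over $C^{s-1}$. So $\mathcal P$ maps $C^s$ to $C^{s-1}$. The usual prism identity gives $\delta\mathcal P+\mathcal P\delta=3^d-\psi$. ∎

**Corollary 1.1.** *An element of $E_2^{p,*}$ which becomes a boundary in some term of the spectral sequence is annihilated by $2^{2p}$.*

*Proof.* Only the differentials $d_{2i+1}$ can be nonzero. Such a differential raises the internal degree by $2i$ and commutes with $\psi$. By Lemma 1.1 its image is annihilated by $3^i-1$.

The differentials arriving in filtration $p$ have $1\le i\le J=\lfloor(p-1)/2\rfloor$. So the boundaries are annihilated by $\prod_{i\le J}(3^i-1)$. The 2-adic valuation of $3^i-1$ is $1$ for odd $i$ and $2+v_2(i)$ for even $i$. The valuation of the product is therefore
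$$J+\lfloor J/2\rfloor+v_2(J!)\le\tfrac52J<2p.\qquad∎$$

## Chapter 2. Higher analogues of Ray's elements

### 2.1. The elements and their projections

Define $f_n\in MSp^{4-4n}(\mathbb{RP}^\infty)$ by the expansion
$$\mathrm{pf}_1(\sigma\otimes_{\mathbb R}\xi)=\sum_{n\ge0}f_ny^n .$$
Ray's elements $\theta_1$ and $\Phi_i$ are obtained by restricting $f_1$ and $f_{2i}$ to $\mathbb{RP}^1$. We shall evaluate products of the $f_n$ on projective spaces of higher dimension.

The space $\mathbb{RP}^\infty$ is the circle bundle of $L^2$. Let $W$ be the Thom spectrum of $-L^2$. There is a cofibration
$$\Sigma^{-2}\mathbb{RP}^\infty_+\longrightarrow W\xrightarrow{\ \pi\ }\mathbb{CP}^\infty_+\xrightarrow{\ \mathrm{tr}\ }\Sigma^{-1}\mathbb{RP}^\infty_+ ,$$
where $\mathrm{tr}$ is the circle transfer. The manifold $\mathbb{CP}^{2M-1}$ is stably symplectic, because its stable tangent bundle is $M$ copies of $L\otimes_{\mathbb C}\mathbb H$ as a real bundle. For $f\in MSp^{-4e}(\mathbb{RP}^\infty)$ put
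$$\Gamma(f,M)=\langle\mathrm{tr}^*f,[\mathbb{CP}^{2M-1}]\rangle\in MSp_{4e+4M-1}.$$
Geometrically this is the value of $f$ on $\mathbb{RP}^{4M-1}$. It is a torsion element, since its dimension is odd.

Put $E=MU\wedge MSp$, and write $x$ for its complex orientation.

**Lemma 2.1.** *Suppose that $\tilde f\in E^*(\mathbb{CP}^\infty)$ restricts to the image of $f$ in $E^*(\mathbb{RP}^\infty)$. Then $\Gamma(f,M)$ is represented in $E_2^{1,*}$ by $\pm\delta\Xi$, where*
$$\Xi=\operatorname{Res}_{z=0}\frac{\tilde f(z)\,dz}{x(2z)\,Y(z)^M}\in C^0\otimes\mathbb Q .$$

*Proof.* We use the usual description of the $e$-invariant. Choose null-homotopies of an odd-dimensional class in $E$ and in $MSp\otimes\mathbb Q$. Their difference is an element $\Xi\in C^0\otimes\mathbb Q$. The first null-homotopy lifts the class to $I\wedge MSp$, and rationally this lift is the image of $\pm\Xi$. Since the cochains are torsion-free, the class is represented by $\pm\delta\Xi$.

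A null-homotopy of $\mathrm{tr}^*f$ is the same as an extension of $f$ over $W$. Identify the rational cohomology of $W$ with series in $z$ having at most a simple pole, so that $\pi^*$ is the inclusion of power series. The complex Thom class of $-L^2$ is then $1/x(2z)$. It restricts to $1$ over $\mathbb{RP}^\infty$. Hence $\tilde f/x(2z)$ is an extension of $f$ in the theory $E$.

An extension $f'$ in $MSp\otimes\mathbb Q$ exists because $\mathrm{tr}^*f$ has odd degree. The two null-homotopies differ by the power series $\omega=\tilde f/x(2z)-f'$. By the Riemann–Roch formula,
$$\langle\omega,[\mathbb{CP}^{2M-1}]\rangle=\pm\operatorname{Res}_{z=0}\omega\,Y^{-M}dz .$$
The contribution of $f'$ lies in $MSp_*\otimes\mathbb Q$ and is annihilated by $\delta$. ∎

Let $z,w$ be the coordinates on two copies of $\mathbb{CP}^\infty$. There is a unique decomposition
$$Y(z+w)=\sum_n\tilde f_n(z)\,Y(w)^n+x(w)\sum_n\tilde f'_n(z)\,Y(w)^n\tag{2.1}$$
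with $\tilde f_n,\tilde f_n'\in E^*(\mathbb{CP}^\infty)$. Over $\mathbb{RP}^\infty\times\mathbb{CP}^\infty$ the left side becomes $\sum f_nY(w)^n$, and the decomposition is unique there too. Hence $\tilde f_n$ restricts to $f_n$.

From now on fix $p\ge1$ and an even number $k\ge\max(4,2p)$. For $1\le s\le p$ and $1\le j\le k$ put
$$m_s=2^{2k+s},\qquad n_j=2^{3k+p+j},\qquad M_s=(k-2)m_s+1 .$$

**Definition 2.1.** $\Gamma_s=\Gamma(f_{n_1}\cdots f_{n_k},M_s)$. We denote by $\Xi_s$ the cochain of Lemma 2.1 formed with $\tilde f=\tilde f_{n_1}\cdots\tilde f_{n_k}$ and $M=M_s$.

The cochain $\Xi_s$ has degree $2d_s$, and $\dim\Gamma_s=2d_s-1$, where
$$d_s=(k-2)(2m_s-1)+\sum_j(2n_j-1).\tag{2.2}$$
Since $(k-2)m_s<n_1$, we have
$$\dim\Gamma_s<8n_k=2^{4k+p+3},\qquad\dim\Gamma_s\equiv3-4k\pmod{32}.\tag{2.3}$$

### 2.2. A family of formal groups

Let $Q(T)$ and $h(T)$ be polynomials divisible by $T^2$ over a $\mathbb Q$-algebra. Define series $Y=Y_Q(z)$ and $x=x_h(z)$ by
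$$z^2=Y+\tfrac14Q(Y),\qquad x=z-\tfrac12h(Y).\tag{2.4}$$

**Lemma 2.2.** *Let $A$ be a torsion-free $\mathbb Z_{(2)}$-algebra, and let $\mathfrak m$ be an ideal with $\mathfrak m^e=0$, where $e\ge2$. Let $h_0,\dots,h_s\in\mathfrak m[T]$ be polynomials all of whose exponents are powers of two not less than $e$. Suppose that*
$$Q\equiv h_0^2\pmod{4\mathfrak m},\qquad h_t\equiv h_0\pmod{2A}.$$
*Then the tuple $(Y_Q;x_{h_0},\dots,x_{h_s})$ is integral.*

*Proof.* Write $h=h_0=\sum b_iT^{e_i}$, $x=x_h$ and $v=(Q-h^2)/4\in\mathfrak m[T]$. By (2.4),
$$-x\bar x=Y+v(Y),\qquad x+\bar x=-h(Y).$$
The first equality shows that $Y\in A[[x\bar x]]$. Together they give
$$Y=x^2+x\,h(Y)-v(Y).$$
Solving by iteration, we find that $Y\in A[[x]]$ and $Y\equiv x^2\pmod{\mathfrak m}$. Therefore
$$x_{h_t}=x-\tfrac12(h_t-h)(Y)\in A[[x]].$$

It remains to check the group law. Since $\mathfrak m^{e_i}=0$, we have $Y^{e_i}\equiv x^{2e_i}\pmod2$. So the logarithm is $z=x+\frac12\lambda(x)$, where
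$$\lambda(x)=h(Y(x))\equiv\sum b_ix^{2e_i}\pmod{2\mathfrak m}.$$
The group law is $x'+x''+\varepsilon$, where $\varepsilon$ is determined by
$$\varepsilon=\tfrac12\bigl(\lambda(x')+\lambda(x'')-\lambda(x'+x''+\varepsilon)\bigr).$$
If $\varepsilon$ has coefficients in $\mathfrak m$, then $(x'+x''+\varepsilon)^{2e_i}\equiv x'^{2e_i}+x''^{2e_i}\pmod 2$. Hence the right side also has coefficients in $\mathfrak m$. Iteration from $\varepsilon=0$ converges in the $(x',x'')$-adic topology and gives an integral solution. ∎

### 2.3. Computation of the projections

Take independent variables $H_s$, $g_j$, $a_{sj}$, and put
$$\mathbf H=\sum_sH_sT^{m_s},\qquad h=\mathbf H+\sum_jg_jT^{n_j},\qquad Q=\mathbf H^2+2\sum_{s,j}a_{sj}T^{m_s+n_j}.\tag{2.5}$$
Give $H_s$, $g_j$, $a_{sj}$ the *weights* $\rho_s$, $\kappa_j$, $\rho_s+\kappa_j$ in the free abelian group on the symbols $\rho_s,\kappa_j$. Give $\rho_s$ the degree $2m_s-1$ and $\kappa_j$ the degree $2n_j-1$.

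The equations (2.4) are then homogeneous, with $z$ and $x$ of degree $-1$ and $Y$ of degree $-2$. So $\Xi_s(Y_Q;x_h)$ is a homogeneous polynomial of degree $d_s$. We call its component of weight
$$(k-2)\rho_s+\kappa_1+\dots+\kappa_k$$
the *principal part*, and denote it by $\Xi_s^0$.

**Lemma 2.3.** *The polynomial $2^{k-1}\Xi_s^0$ has coefficients in $\mathbb Z_{(2)}$. It is congruent modulo $2$ to*
$$G_s(g)=\sum_SH_s^{|S|-2}\prod_{j\in S}g_j\prod_{j\notin S}a_{sj},$$
*where $S$ runs over the nonempty subsets of $\{1,\dots,k\}$ of even cardinality.*

*Proof.* We may set $H_t=a_{tj}=0$ for $t\ne s$. We omit the index $s$ from $H_s$, $a_{sj}$, $m_s$, $M_s$ and $\Xi_s$.

Let $\mathcal O=\mathbb Z_{(2)}[H/2,\,g_j/2,\,a_j/2]$, and let $\mathfrak n$ be the ideal generated by these variables. The polynomials $u=h/2$ and
$$q=Q/4=(H/2)^2T^{2m}+\sum_j(a_j/2)T^{m+n_j}$$
have coefficients in $\mathfrak n$. Hence $Y/z^2$, $x(2z)/2z$ and all the $\tilde f_n$ have coefficients in $\mathcal O$. The element $2\Xi\in\mathcal O$ is the coefficient of $z^{2M}$ in
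$$\tilde f_{n_1}\cdots\tilde f_{n_k}\cdot\frac{2z}{x(2z)}\cdot\Bigl(\frac{z^2}{Y}\Bigr)^M.\tag{2.6}$$

We compute over $\mathcal O/(2^{k+1},\mathfrak n^{2k})$, using the following rule.

$(*)$ *If the derivative of a polynomial $P$ is divisible by $2^{2k}$, and $\varepsilon$ has coefficients in $\mathfrak n$, then $P(U+\varepsilon)=P(U)$.*

Indeed, $i$ times the $i$-th Taylor coefficient of $P$ is a Taylor coefficient of $P'$. Also $v_2(i)\le k-1$ for $0<i<2k$, and $\varepsilon^{2k}=0$. The rule applies to $q$ and to $T^{M-1}$, since their exponents are divisible by $m$.

**1.** By $(*)$ we have $Y=z^2-q(z^2)$ and $(z^2/Y)^{M-1}=1$. Since $n_1>M$, it follows that
$$(z^2/Y)^M\equiv\sum_{i\ge0}(H/2)^{2i}z^{(4m-2)i}\pmod{z^{2M+1}}.$$

**2.** We have $x(2z)/2z=1-u(Y(2z))/2z$. This equals $1$, because $Y(2z)$ is divisible by $4z^2$ and $u$ is divisible by $T^m$.

**3.** Put $T=Y(w)$, so that $w^2=T+q(T)$ and $w=x(w)+u(T)$. We have
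$$Y(z+w)=z^2+2zw+w^2-q\bigl((z+w)^2\bigr).$$
In the last term, the coefficients of odd powers of $w$ are divisible by $2m$, and so they vanish. The even part is $P(w^2)$ for a polynomial $P$ over $\mathcal O[z]$ whose derivative is divisible by $m$. By $(*)$ it equals $P(T)$. Comparing with (2.1), we obtain
$$\sum_n\tilde f_nT^n=z^2+T+q(T)+2z\,u(T)-P(T).$$

Thus $\tilde f_{n_j}$ is $zg_j$ minus the coefficient of $w^{2n_j}$ in
$$(H/2)^2(z+w)^{4m}+\sum_i(a_i/2)(z+w)^{2m+2n_i}.$$
The first summand and the summands with $i<j$ have degree less than $2n_j$. The summands with $i>j$ contribute multiples of $z^{2n_1}$. The summand with $i=j$ contributes $(a_j/2)z^{2m}$ times
$$\binom{2m+2n_j}{2m}=\prod_{l=1}^{2m}\Bigl(1+\frac{2n_j}{l}\Bigr)\equiv1\pmod{2^{k+1}},$$
because $2^{k+1}$ divides $n_j/m$. Therefore
$$\tilde f_{n_j}\equiv g_jz-(a_j/2)z^{2m}\pmod{z^{2M+1}}.$$

**4.** Substitute these expressions into (2.6). Choose the term $g_jz$ for $j\in S$, the other term for $j\notin S$, and the $i$-th term of the sum in step 1. The resulting exponent of $z$ is
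$$|S|+2m(k-|S|)+(4m-2)i=2M+(2m-1)(2i+2-|S|).$$
It equals $2M$ exactly when $|S|=2i+2$. Then $k-|S|$ is even, so the signs cancel. We get
$$2\Xi\equiv2^{2-k}G_s(g)\pmod{(2^{k+1},\mathfrak n^{2k})}.$$

A monomial of the principal weight has at most $2k-2$ factors. Hence
$$2\Xi^0_s-2^{2-k}G_s(g)\in2^{k+1}\cdot2^{-(2k-2)}\,\mathbb Z_{(2)}[H,g,a].$$
Multiplying by $2^{k-2}$ gives the assertion. ∎

## Chapter 3. The product in the cell $E_2^{p,*}$

We construct a linear functional on $p$-cochains. It has small denominators on coboundaries and a large denominator on the product $\delta\Xi_1\cdots\delta\Xi_p$.

### 3.1. A functional on cochains

Put $D=p(2k-2)$ and
$$B=\mathbb Q[H_s^{\pm1},a_{sj},\tau]/(\tau^{D+1}).$$
Define $g_{0j}=0$, and $g_{tj}=a_{tj}/H_t$ for $1\le t\le p$. We now take
$$Q=\tau^2\Bigl(\mathbf H^2+2\sum_{s,j}a_{sj}T^{m_s+n_j}\Bigr),\qquad h_t=\tau\Bigl(\mathbf H+\sum_jg_{tj}T^{n_j}\Bigr).$$
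Let $Y=Y_Q$ and $x_t=x_{h_t}$ for $0\le t\le p$.

For $b\in B$, let $\Lambda(b)\in\mathbb Q$ be the coefficient in $b$ of the monomial
$$\tau^D\prod_sH_s^{-2}\prod_{s,j}a_{sj}.\tag{3.1}$$
For a $p$-cochain $\alpha$, put $\Lambda(\alpha)=\Lambda\bigl(\alpha(Y;x_0,\dots,x_p)\bigr)$.

**Lemma 3.1.** *If $\beta\in C^{p-1}$, then $\Lambda(\delta\beta)\in2^{-pk+k/2}\,\mathbb Z_{(2)}$.*

*Proof.* For $t\ge1$, negative powers of $H_t$ occur only in the series $x_t$. So the summand of $\delta\beta$ which omits $x_t$ is annihilated by $\Lambda$. Therefore
$$\Lambda(\delta\beta)=\Lambda\bigl(\beta(Y;x_1,\dots,x_p)\bigr).$$

Write $g_j=g_{1j}$, and $c_{sj}=\frac12(a_{sj}-H_sg_j)$ for $s\ge2$. Let $A\subset B$ be the $\mathbb Z_{(2)}$-subalgebra generated by
$$\tau,\quad H_s^{\pm1},\quad g_j,\quad c_{sj},\quad g_j^2/4,\quad g_ig_j/2\ \ (i<j).$$
Put $\mathfrak m=\tau A$. Then $\mathfrak m^{D+1}=0$ and $m_1>D$. Moreover,
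$$h_t-h_1=2\tau\sum_j\frac{c_{tj}}{H_t}T^{n_j}\qquad(t\ge2),$$
$$Q-h_1^2=\tau^2\Bigl(4\sum_{s\ge2,\,j}c_{sj}T^{m_s+n_j}-\sum_jg_j^2T^{2n_j}-2\sum_{i<j}g_ig_jT^{n_i+n_j}\Bigr)\in4\mathfrak m[T].$$
By Lemma 2.2 the tuple $(Y;x_1,\dots,x_p)$ is integral over $A$. It remains to estimate $\Lambda$ on a product of generators of $A$.

Fix $j$. The variables $a_{1j},\dots,a_{pj}$ enter such a product through a factor
$$g_j^{r}\prod_{s\ge2}c_{sj}^{r_s}.$$
For the monomial $a_{1j}\cdots a_{pj}$ to occur, this factor must have degree $p$, and every $r_s$ must be positive. There are two cases.

a) $r=1$ and all $r_s=1$. The coefficient of $a_{1j}\cdots a_{pj}$ is $2^{1-p}/H_1$.

b) $r=0$, one exponent $r_s$ equals $2$, and the others equal $1$. The coefficient is $-2^{1-p}H_s/H_1$.

So each index $j$ contributes the denominator $2^{p-1}$, and each $g_j$ occurs at most once. In particular, no generator $g_j^2/4$ occurs, and at most $k/2$ generators $g_ig_j/2$ occur. The total denominator divides $2^{(p-1)k+k/2}$. ∎

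### 3.2. The value on the product

**Lemma 3.2.** *The number $2^{p(k-1)}\Lambda(\delta\Xi_1\cdots\delta\Xi_p)$ is a unit of $\mathbb Z_{(2)}$.*

*Proof.* The value of the product on our tuple is
$$\prod_{s=1}^p\bigl(\Xi_s(Y;x_s)-\Xi_s(Y;x_{s-1})\bigr).\tag{3.2}$$
The element $\Xi_s(Y;x_t)$ is obtained from the polynomial of Section 2.3 in two steps. We multiply each monomial by $\tau$ raised to the sum of the coordinates of its weight, and we substitute $g_j=g_{tj}$. This substitution preserves weights. The monomial (3.1) has weight
$$(k-2)\sum_s\rho_s+p\sum_j\kappa_j.$$

**1.** We show that only principal parts contribute. Consider a contribution to (3.1). Let the component taken from the $s$-th factor have weight $\sum r_t\rho_t+\sum r'_j\kappa_j$. All its coordinates are nonnegative, and their sum is at most $D$. Its degree is $d_s$.

Reduce the equality of degrees modulo $2m_1>D$. By (2.2) we obtain $\sum r_t+\sum r_j'=2k-2$. Consequently
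$$\sum r_tm_t+\sum r_j'n_j=(k-2)m_s+\sum n_j.$$
Now reduce modulo $n_1>2km_p$. This gives
$$\sum r_tm_t=(k-2)m_s,\qquad\sum r_j'n_j=\sum n_j.$$

Since $\sum n_j<2n_k$, every factor has $r_k'\le1$. These numbers add up to $p$ over the $p$ factors, so they all equal $1$. Descending induction on $j$ gives $r_j'=1$ for every $j$ and every factor.

It follows that $\sum r_t=k-2$. For $s=p$, the equality $\sum r_tm_t=(k-2)m_p$ then forces $r_p=k-2$. This uses the whole weight in $\rho_p$, so the other factors have $r_p=0$. Descending induction on $s$ shows that each factor contributes its principal part.

**2.** By Lemma 2.3, the number in question lies in $\mathbb Z_{(2)}$. Modulo $2$ it is the coefficient of $\prod H_s^{-2}\prod a_{sj}$ in
$$\prod_{s=1}^p\bigl(G_s(g_{s\bullet})-G_s(g_{s-1,\bullet})\bigr),$$
where $g_{t\bullet}=(g_{t1},\dots,g_{tk})$. Directly from the definition,
$$G_s(g_{s\bullet})=(2^{k-1}-1)\,H_s^{-2}\prod_ja_{sj},\qquad G_1(g_{0\bullet})=0.$$
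For $s\ge2$, every monomial of $G_s(g_{s-1,\bullet})$ contains some variable $a_{s-1,j}$.

The first factor supplies all the variables $a_{1j}$. So from the second factor we must take $G_2(g_{2\bullet})$, which supplies all the $a_{2j}$, and so on. The coefficient is $(2^{k-1}-1)^p$, which is odd. ∎

**Theorem 3.1.** *The class of $\delta\Xi_1\cdots\delta\Xi_p$ in $E_2^{p,*}$ has order at least $2^{k/2-p}$.*

*Proof.* Suppose that $2^a$ times this cocycle is a coboundary. Lemmas 3.1 and 3.2 give
$$a-p(k-1)\ge-pk+k/2,$$
that is, $a\ge k/2-p$. ∎

## Chapter 4. Construction of nonzero products in $MSp_*$

*Proof of part (i) of the Main Theorem.* Take $k=6p+2N$. The statements about dimensions follow from (2.3).

By Lemma 2.1 and multiplicativity, $\Gamma_1\cdots\Gamma_p$ has filtration at least $p$ and is represented by $\pm\delta\Xi_1\cdots\delta\Xi_p$. Suppose that $2^a\Gamma_1\cdots\Gamma_p$ is zero or has filtration greater than $p$. Then $2^a$ times its representative is a boundary in the spectral sequence. By Corollary 1.1, the representative is annihilated in $E_2$ by $2^{a+2p}$. Theorem 3.1 now gives
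$$a\ge k/2-3p=N.$$
Hence the product has order at least $2^N$. Since $N\ge1$, the case $a=0$ is excluded, and the filtration is exactly $p$. ∎

For the upper bound put $U_1=\theta_1$, and $U_i=\Phi_{2^{i-2}}$ for $i\ge2$. Then $\dim U_i=2^{i+1}-3$. We use two published results.

1\) $U_i^4=0$ for all $i$. For $i\ge2$ this is Bakuradze's theorem [B1], [B2]. For $i=1$ it follows from the relation $\eta^4=0$ in the sphere.

2\) Symplectic cobordism with singularities $U_1,U_2,\dots$ has torsion-free coefficients [V2]. In the language of modules [EKMM, Chapter V], this theory is
$$K=MSp/U_1\wedge_{MSp}MSp/U_2\wedge_{MSp}\cdots.$$

**Theorem 4.1.** *If $n<2^{j+2}-3$, then $\varphi(n)\le3j$.*

*Proof.* The $MSp$-module $K$ has only even-dimensional cells. So its rational homotopy is even, and by 2) all its homotopy is even. The module $I\wedge K$ has only odd-dimensional cells. By obstruction theory, the map $I\wedge K\to K$ is null.

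Form the smash product over $MSp$
$$X=\bigwedge_{i\le j}MSp/U_i^4\ \wedge\ \bigwedge_{i>j}MSp/U_i .$$
By 1), the unit of the first factor is split injective. The remaining factors add cells only in dimensions greater than $\dim U_{j+1}=2^{j+2}-3$. Therefore $MSp_d\to\pi_dX$ is injective for $d\le n$.

Each module $MSp/U_i^4$ has a filtration with four layers, each a suspension of $MSp/U_i$. The product filtration of $X$ has $3j+1$ layers, each a wedge of suspensions of $K$. It follows that the map $I^{\wedge(3j+1)}\wedge X\to X$ is null. So every element of filtration greater than $3j$ maps to zero in $\pi_*X$. ∎

*Proof of part (ii).* Torsion elements have positive filtration, so $\ell(n)\le\varphi(n)$. For $n\ge2$, the least $j$ with $n<2^{j+2}-3$ satisfies $j\le\log_2n$. Theorem 4.1 then gives the upper bound.

Part (i) with $N=1$ gives a nonzero product of length $p$ in a dimension less than
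$$p\,2^{25p+11}\le2^{26p+10}.$$
Hence $\ell(n)\ge\lfloor(\log_2n-10)/26\rfloor$, which gives the lower bound. ∎

For part (iii) we need to equalize dimensions. Roush [Ro] proved that every sixteenth power in unoriented cobordism contains a stably symplectic manifold. Choose $V\in MSp_{32}$ mapping to $[\mathbb{RP}^2]^{16}$.

**Lemma 4.1.** *Multiplication by $V$ is injective on $MSp_*$.*

*Proof.* The total Landweber–Novikov operation is an injective ring homomorphism
$$MSp_*\longrightarrow MSp_*MSp=MSp_*[b_1,b_2,\dots].$$
Filter the target by the dimension of the coefficients. The lowest term of the image of $V$ is its Hurewicz image $\bar V\in\mathbb Z_{(2)}[b]$, which is nonzero modulo $2$.

Each group $MSp_d$ has a finite filtration with quotients $\mathbb Z/2$ and $\mathbb Z_{(2)}$. So multiplication by $\bar V$ is injective on $MSp_d[b]$. If $v\ne0$, the lowest term of the image of $Vv$ is therefore nonzero. ∎

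*Proof of part (iii).* Apply the construction of part (i) with $p=2r$ and $N=r+1$. By (2.3) all the $\Gamma_s$ have the same dimension modulo $32$. So we can choose $e_i\ge0$ such that
$$\gamma=\sum_{i=1}^rV^{e_i}\,\Gamma_{2i-1}\Gamma_{2i}$$
is homogeneous. It is a torsion element. The $\Gamma_s$ have odd dimension, so $2\Gamma_s^2=0$, and
$$2\gamma^r=2\cdot r!\;V^{e_1+\dots+e_r}\,\Gamma_1\cdots\Gamma_{2r}.$$
Since $v_2(2\cdot r!)\le r<N$, this element is nonzero by part (i) and Lemma 4.1. ∎

Vershinin [V1] showed that $KO$-characteristic numbers do not decide symplectic cobordism. The same is true for a much larger class of theories.

**Corollary 4.1.** *Let $F$ be a spectrum with a unit map $S^0\to F$. Suppose that $F$ lies in the thick ideal generated by $MU$. Then the kernel of the Hurewicz homomorphism $MSp_*\to F_*(MSp)$ contains elements of arbitrarily large finite order. In particular, the map $MSp_*\to\pi_*L_nMSp$ is not injective for any $n$.*

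*Proof.* The spectra $F$ for which some map $I^{\wedge p}\wedge F\to F$ is null form a thick ideal containing $MU$. For such a $p$, all the products in part (i) map to zero in $F_*(MSp)$. By the Hopkins–Ravenel theorem [Ra2, Chapter 8], the spectrum $L_nS^0$ satisfies the hypothesis, and $L_nMSp=L_nS^0\wedge MSp$. ∎
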